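\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\N}{\mathscr{N}}
\newcommand{\Hh}{\mathscr{H}}
\newcommand{\p}{\partial}

\title{Alice Rings in Spin--1 Bose--Einstein Condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider monopoles of the antiferromagnetic spin--1 Gross--Pitaevskii energy on $\R^3$. Every monopole is shown to be either the radial hedgehog or an Alice ring, that is, a nowhere vanishing solution with a closed half--quantum vortex. The hedgehog is unstable exactly when the ratio of the two coupling constants is below a threshold in $(1/18,1/2]$. In this whole range we construct energy minimizing Alice rings and axially symmetric ones. This proves the prediction of Ruostekoski--Anglin \cite{RA03} for a homogeneous condensate. The size of the rings is also estimated.
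\end{abstract}

\tableofcontents

\section{Introduction}

A Bose--Einstein condensate of spin--1 atoms is described by an order parameter $\psi=a+ib$ with $a,b\in\R^3$. Its density is $|\psi|^2$, its spin density is $2F$ with $F:=a\times b$, and its singlet amplitude is $\psi\cdot\psi:=\psi_1^2+\psi_2^2+\psi_3^2$. These quantities are related by
\begin{equation}\label{lagrange}
|\psi\cdot\psi|^2+4|F|^2=|\psi|^4 .
\end{equation}
Accordingly, a condensate is in one of four states at a given point.
\begin{enumerate}
\item[(1).] It is empty if $\psi=0$;
\item[(2).] It is polar if $\psi\neq0$ and $F=0$;
\item[(3).] It is ferromagnetic if $\psi\neq0$ and $\psi\cdot\psi=0$;
\item[(4).] It is partially magnetized if $F\neq0$ and $\psi\cdot\psi\neq0$.
\end{enumerate}
Outside the defect set $Z(\psi):=\{x:\psi\cdot\psi(x)=0\}$, we can write $\psi=e^{i\theta}(p+iq)$ with $p\cdot q=0$ and $|p|>|q|$. The phase $\theta$ and the director $n=p/|p|$ are determined up to the substitution $(\theta,n)\mapsto(\theta+\pi,-n)$. A loop which avoids $Z(\psi)$ is called a \emph{half--quantum loop} if $\psi\cdot\psi$ has odd winding number along it. Along such a loop the phase advances by an odd multiple of $\pi$ and the director comes back reversed.

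\subsection{The monopole problem and earlier works}

With the bulk density and the density healing length as units, the energy of a homogeneous condensate \cite{H98,OM98} is
\begin{equation}\label{energy}
E(\psi;\Omega):=\int_\Omega e(\psi),\qquad e(\psi):=|\nabla\psi|^2+W(\psi),\qquad W(\psi):=\frac12\big(1-|\psi|^2\big)^2+2\gamma|F|^2 .
\end{equation}
The parameter $\gamma=c_2/c_0$ is the ratio of the spin--dependent to the spin--independent coupling constant. We assume $\gamma>0$, which is the antiferromagnetic case. For sodium, $\gamma$ is about $0.04$. Identifying $\C^3$ with $\R^6$, the Euler--Lagrange equation is $2\Delta\psi=\nabla W(\psi)$, or explicitly
\begin{equation}\label{EL}
-\Delta\psi=\big(1-|\psi|^2\big)\psi-\gamma\big(|\psi|^2\psi-(\psi\cdot\psi)\overline\psi\,\big).
\end{equation}
The potential $W$ vanishes on $\N:=\{e^{i\theta}n:\theta\in\R,\ n\in\Sp^2\}$, which is isometric to $(\Sp^1\times\Sp^2)/\Z_2$. The far field of a point defect of unit charge is modelled on the family
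$$\Hh:=\Big\{x\mapsto e^{i\alpha}\,T\frac{x}{|x|}\ :\ \alpha\in\R,\ T\in\mathrm O(3)\Big\}.$$
Each map in $\Hh$ has energy $8\pi R$ on the ball $B_R$.

\begin{defn}\label{defmono}
A monopole is a nonconstant smooth solution $\psi:\R^3\to\C^3$ of \eqref{EL} such that $|\psi|\le1$ and $\limsup_{R\to\infty}R^{-1}E(\psi;B_R)\le8\pi$. It is minimizing if no compactly supported perturbation lowers its energy, and stable if its second variation is nonnegative on such perturbations. It is an Alice ring if it vanishes nowhere and has a half--quantum loop.
\end{defn}

The simplest monopole is the hedgehog $u(x):=f(|x|)\,x/|x|$, where
\begin{equation}\label{ode}
f''+\frac2rf'-\frac2{r^2}f+(1-f^2)f=0,\qquad f(0)=0,\qquad f(\infty)=1 .
\end{equation}
The map $u$ is smooth, and $f'>0$ on $[0,\infty)$. See \cite{MP10}. The hedgehog solves \eqref{EL} for every $\gamma$ and has an empty core. It was introduced in spinor condensates by Stoof--Vliegen--Al Khawaja \cite{SVA01} in 2001. In 2003, Ruostekoski--Anglin \cite{RA03} predicted from energy estimates and simulations that this core is unstable when $\gamma$ is small. According to them, the empty point is replaced by a ferromagnetic half--quantum vortex ring, whose size is set by the spin healing length $\gamma^{-1/2}$. A similar instability had been found numerically in Alice electrodynamics \cite{BS02}. The decay of a monopole into an Alice ring was observed in a condensate in 2023 \cite{B23}.

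We know of no rigorous result on these rings. The mathematical theory of spin--1 condensates has mainly dealt with ground states and dynamics; see the review \cite{BC18}. The closest work is that of Millot--Pisante \cite{MP10} on real--valued maps. They show that $u$ is minimizing among maps into $\R^3$, and that it is, up to symmetries, the only real minimizing monopole. For $\gamma=0$, the escape of minimizers into additional components is studied in \cite{INSZ20}. In the Landau--de Gennes theory of nematics, where there is no phase, non--vanishing cores and ring disclinations are obtained in \cite{CL17,Y20,DMP21,TY21}. Those results concern bounded domains at sufficiently low temperature, or the limiting model with constant norm. Here we work on $\R^3$, and reach the entire range of $\gamma$ in which the hedgehog is unstable.

\subsection{Axially symmetric configurations}

Let $(\rho,z)$ be the cylindrical variables, and $e_\rho$ the horizontal radial direction. We call $\psi$ \emph{symmetric} if
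\begin{equation}\label{ansatz}
\psi=(w_1+iw_2)\,e_\rho+(w_3+iw_4)\,e_3,\qquad w_k=w_k(\rho,z)\in\R,
\end{equation}
with $w_1,w_4$ even and $w_2,w_3$ odd in $z$. Equivalently, $\psi(Tx)=T\psi(x)$ for all $T\in\mathrm O(3)$ which fix $e_3$, and $\psi(\sigma x)=\sigma\overline{\psi(x)}$ for the reflection $\sigma$ in the plane $\{z=0\}$. These linear symmetries preserve $E$. Hence critical points in the symmetric class solve \eqref{EL}. For a symmetric map,
\begin{align}
e(\psi)&=|\nabla w|^2+\frac{w_1^2+w_2^2}{\rho^2}+\frac12\big(1-|w|^2\big)^2+2\gamma\,(w_1w_4-w_2w_3)^2,\label{symenergy}\\
\operatorname{Im}(\psi\cdot\psi)&=2(w_1w_2+w_3w_4).\label{imag}
\end{align}

\subsection{Main results}

The first theorem requires neither symmetry nor stability.

\begin{thm}[\bf The two kinds of monopoles]\label{thmA}
Let $0<\gamma\le\Gamma$ and let $\psi$ be a monopole.
\begin{enumerate}
\item[$\mathrm{(1).}$] As $R\to\infty$, we have $R^{-1}E(\psi;B_R)\to8\pi$ and $\inf_{h\in\Hh}\|\psi-h\|_{L^\infty(\p B_R)}\to0$. The set $Z(\psi)$ is compact and nonempty, and $\operatorname{diam}Z(\psi)\le C\gamma^{-1/2}$ with $C$ depending only on $\Gamma$;
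\item[$\mathrm{(2).}$] If $\psi(x_0)=0$ for some $x_0$, then $\psi=e^{i\alpha}\,Tu(\cdot-x_0)$ with $\alpha\in\R$ and $T\in\mathrm O(3)$;
\item[$\mathrm{(3).}$] Otherwise $\psi$ is an Alice ring. Every half--quantum loop has odd linking number with some simple closed curve on which $\psi$ is ferromagnetic.
\end{enumerate}
\end{thm}

\begin{thm}[\bf Core instability]\label{thmB}
There is a constant $\gamma_c\in(1/18,\,1/2]$ such that the hedgehog is stable if and only if $\gamma\ge\gamma_c$. For $\gamma<\gamma_c$, the second variation is negative on a symmetric perturbation.
\end{thm}

In particular, the value of $\gamma$ for sodium lies in the range of the next theorem.

\begin{thm}[\bf Alice ring solutions and their vortices]\label{thmC}
Let $0<\gamma<\gamma_c$.
\begin{enumerate}
\item[$\mathrm{(1).}$] There exists a minimizing monopole. Every stable monopole, and so every minimizing one, is an Alice ring;
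\item[$\mathrm{(2).}$] There exists a symmetric Alice ring $\psi$, minimizing among symmetric maps, with $\psi(x)-x/|x|\to0$ as $|x|\to\infty$. Its defect set consists of finitely many circles centered at $0$ in the plane $\{z=0\}$. Along a small meridian of each circle, the winding number of $\psi\cdot\psi$ is $0$ or $\pm1$. It is $\pm1$ for an odd number of these circles;
\item[$\mathrm{(3).}$] There are universal constants $\gamma_0,C>0$ such that, for $\gamma\le\gamma_0$, every stable monopole satisfies
$$|\nabla\psi|^2+\big(1-|\psi|^2\big)\le C\gamma\quad\text{on }\R^3,\qquad C^{-1}\gamma^{-1/2}\le\operatorname{diam}Z(\psi)\le C\gamma^{-1/2}.$$
\end{enumerate}
\end{thm}

\begin{rmk}
Three finer questions are not answered here. We do not prove that the minimizing monopoles in item (1) are symmetric, or that the ring in item (2) has only one circle. For $\gamma\ge\gamma_c$, we prove that the hedgehog is stable, but not that it is minimizing.
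\end{rmk}

\subsection{Ideas of the proofs}

\subsubsection{Blow--down with two length scales}
The equation has a density scale $1$ and a spin scale $\gamma^{-1/2}$. Between the two, solutions look like harmonic maps into $\Sp^5$. Beyond the second, they look like harmonic maps into $\N$. We prove a Bochner inequality whose constant does not degenerate as $\gamma\to0$. With it, the blow--down analysis of Lin \cite{L99} and Lin--Wang \cite{LW02} can be carried out in both ranges at once. A concentration line would use up the whole energy $8\pi$, and could not be balanced. Since no minimality is used, the result also applies to symmetric minimizers.

\subsubsection{Empty cores and half--quantum loops}
If a monopole has a zero, we divide it by $f$, following Mironescu \cite{M96} and Millot--Pisante \cite{MP10}. The spin energy is homogeneous of degree four, and so enters their identity with the right sign. If there is no zero, the spin direction is defined on the defect set, and it is orthogonal to the director. An orientable director would then have degree zero at infinity. A related argument for biaxial nematics appears in \cite{DMP21}.

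\subsubsection{The threshold and the symmetric ring}
The bound $\gamma_c\le1/2$ is obtained by turning an imaginary perturbation $i\chi$ into the three real perturbations $e_k\times\chi$. The bound $\gamma_c>1/18$ comes from an explicit test function. To locate the symmetric ring, we take absolute values of the components, apply the strong maximum principle, and look for a change of sign on the equatorial plane. This argument is used for nematic rings by Yu \cite{Y20} and Tai--Yu \cite{TY21}.

\subsection{Notations}
\begin{itemize}
\item $\langle\cdot,\cdot\rangle$ is the real inner product on $\C^3=\R^6$, and $\Sp^5$ is its unit sphere;
\item $r=|x|$, $\omega=x/|x|$, and $B_r(x)$ is the open ball with center $x$ and radius $r$;
\item $\Theta(x,r):=r^{-1}E(\psi;B_r(x))$. We write $\Theta_j$ for a sequence $\psi_j$ with parameters $\gamma_j$;
\item All solutions satisfy $|\psi|\le1$, and all parameters lie in $(0,\Gamma]$ for a fixed $\Gamma$. Constants may depend on $\Gamma$. Subsequences are not relabelled.
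\end{itemize}

\part*{Part I: Structure of monopoles}
\addcontentsline{toc}{part}{Part I: Structure of monopoles}

\section{Blow--down analysis}

\subsection{Some preliminary estimates}

The stress tensor of a solution is divergence free. That is,
\begin{equation}\label{stress}
\int e(\psi)\operatorname{div}X-2\sum_{k,l}\langle\p_k\psi,\p_l\psi\rangle\,\p_kX_l=0
\end{equation}
for all compactly supported vector fields $X$. Radial fields give the monotonicity formula
\begin{equation}\label{mono}
\frac{\p}{\p r}\Theta(x,r)=\frac2r\int_{\p B_r(x)}|\p_r\psi|^2+\frac2{r^2}\int_{B_r(x)}W(\psi).
\end{equation}
In particular, a monopole satisfies $\Theta(x,r)\le8\pi$ for all $x$ and $r$. The following lemma is proved in Appendix A.1.

\begin{lem}\label{epsreg}
There are $C_0,\epsilon_0>0$, depending only on $\Gamma$, such that every solution satisfies
\begin{equation}\label{bochner}
\Delta e(\psi)\ge2|\nabla^2\psi|^2-C_0\,e(\psi)^2 .
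\end{equation}
Moreover, if $\Theta(x,r)\le\epsilon_0$, then $e(\psi)\le64\,r^{-2}$ on $B_{r/4}(x)$.
\end{lem}

On $Z(\psi)$, the identity \eqref{lagrange} gives $W=\frac12(1-|\psi|^2)^2+\frac\gamma2|\psi|^4\ge\frac{\gamma}{2(1+\gamma)}$. Hence
\begin{equation}\label{lower}
\Theta(y,r)>\epsilon_0\qquad\text{if }y\in Z(\psi)\text{ and }\gamma r^2>128(1+\Gamma).
\end{equation}

Given solutions $\psi_j$, points $x_j$ and scales $R_j>0$, we put
\begin{equation}\label{scaled}
v_j(x):=\psi_j(x_j+R_jx),\qquad W_j:=R_j^2\,W(v_j),\qquad e_j:=|\nabla v_j|^2+W_j .
\end{equation}
The formulas \eqref{stress}--\eqref{bochner} and Lemma \ref{epsreg} are invariant under this scaling.

\begin{lem}\label{limits}
Suppose that $e_j$ is locally bounded on an open set $\Omega$, uniformly in $j$, and that $W_j\to0$ in $L^1_{\mathrm{loc}}(\Omega)$. Along a subsequence, $v_j$ converges locally uniformly and strongly in $H^1_{\mathrm{loc}}(\Omega)$ to a smooth map $v$, and one of the following cases occurs:
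\begin{enumerate}
\item[$\mathrm{(1).}$] $\lim\gamma_jR_j^2\in(0,\infty]$, and $v$ is a harmonic map into $\N$;
\item[$\mathrm{(2).}$] $\lim\gamma_jR_j^2=0$, $\lim R_j\in(0,\infty]$, and $v$ is a harmonic map into $\Sp^5$;
\item[$\mathrm{(3).}$] $\lim R_j=0$, and $\Delta v=0$.
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof]
Integrating \eqref{bochner} against cut--off functions bounds $v_j$ in $H^2_{\mathrm{loc}}$. This gives the convergence, with a locally Lipschitz limit in $H^2_{\mathrm{loc}}$. Case (3) is clear from the equation. In the other two cases, $W_j\to0$ forces $v$ to take values in $\N$ and in $\Sp^5$, respectively.

Let $K$ be a skew--symmetric endomorphism of $\R^6$. The equation gives $|\operatorname{div}\langle Kv_j,\nabla v_j\rangle|\le C_K\gamma_jR_j^2$. This divergence vanishes if $K$ is a generator of $\mathrm U(1)\times\mathrm{SO}(3)$, since that group preserves $W$. Therefore $\langle Kv,\Delta v\rangle=0$ for these generators in case (1), and for all $K$ in case (2). The vectors $Kv$ span the tangent space of the target. Hence $v$ is a locally Lipschitz harmonic map, and so is smooth.
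\end{proof}

We recall three classical facts. A harmonic map of finite energy on $\R^2$ extends to a harmonic map on $\Sp^2$ \cite{SaU81}. A harmonic map from $\Sp^2$ to $\N$ lifts to $\R\times\Sp^2$. It therefore equals $e^{i\alpha}n$ with $\alpha$ constant and $n$ conformal or anticonformal, and its Dirichlet integral is $8\pi|\deg n|$. A nonconstant harmonic map from $\Sp^2$ to $\Sp^5$ is a branched minimal immersion of area at least $4\pi$ \cite{C67}. Thus, for both targets,
\begin{equation}\label{gap}
\text{a nonconstant harmonic map on $\R^2$ or on $\Sp^2$ has Dirichlet integral at least $8\pi$.}
\end{equation}

\subsection{Absence of concentration}

\begin{prop}\label{blowdown}
Let $\psi_j$ be solutions on $B_{L_jR_j}(x_j)$, where $L_j\to\infty$ and $R_j\to\infty$. Suppose that $\gamma_jR_j^2$ tends to $\infty$ or to $0$. Suppose also that there is $\lambda\in(0,8\pi]$ such that
$$\Theta_j(x_j,tR_j)\longrightarrow\lambda\qquad\text{for every }t>0 .$$
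Then $\lambda=8\pi$. Along a subsequence, the maps $v_j$ in \eqref{scaled} converge locally uniformly and strongly in $H^1_{\mathrm{loc}}$ on $\R^3\setminus\{0\}$ to a $0$--homogeneous map $v$ with $|v|=1$ and $\int_{\Sp^2}|\nabla v|^2=8\pi$. If $\gamma_jR_j^2\to\infty$, then $v\in\Hh$.
\end{prop}

\begin{proof}[\bf Proof]
\textbf{Step 1. The limit measure is a balanced cone.} By \eqref{mono}, for all $0<s<t$,
\begin{equation}\label{small}
\int_{B_t\setminus B_s}|\p_rv_j|^2+\int_{B_t}W_j\longrightarrow0 .
\end{equation}
Let $\mu$ be a weak limit of $e_j\,dx$. Then $\mu(B_t)=\lambda t$. Take $X=g(x)x$ in \eqref{stress}, with $g\in C_c^\infty(\R^3\setminus\{0\})$. In view of \eqref{small}, we obtain $\int(g+x\cdot\nabla g)\,d\mu=0$. Hence $\mu=dr\otimes\nu$ in polar coordinates, where $\nu$ is a measure on $\Sp^2$ of mass $\lambda$. Next take $X=\eta(r)e_k$, with $\eta=1$ near $0$. This gives
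\begin{equation}\label{balance}
\int_{\Sp^2}\omega\,d\nu=0 .
\end{equation}
At a point $x=r\omega\ne0$, the ratio $s^{-1}\mu(B_s(x))$ tends to $2\nu(\{\omega\})$ as $s\to0$.

\medskip
\noindent\textbf{Step 2. No atom of $\nu$ has mass larger than $\epsilon_0/4$.} Suppose that there is such an atom. Put $h_j(r):=\int_{\p B_r}|\p_rv_j|^2+W_j$. By \eqref{small} and the weak $L^1$ estimate for the maximal function, we can choose $r_j\in(1,2)$ so that
\begin{equation}\label{maximal}
\sup_{0<s<1/2}\ \frac1s\int_{r_j-s}^{r_j+s}h_j\longrightarrow0 .
\end{equation}
The function
$$s\longmapsto\max_{|y|=r_j}\ \frac1s\int_{B_s(y)}e_j$$
is continuous and nondecreasing, and tends to $0$ with $s$. For each fixed $s>0$, it exceeds $\epsilon_0/2$ when $j$ is large. Hence it equals $\epsilon_0/2$ at some $s_j\to0$. Let $y_j$ be a corresponding maximum point. We may assume that $y_j\to r_*\omega_*$, where $|\omega_*|=1$. Put $m:=\nu(\{\omega_*\})$.

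Consider $V_j(x):=v_j(y_j+s_jx)$, and let $\mu_*$ be a weak limit of the energy measures of these maps. By monotonicity, $\mu_*(B_t)\le2mt$ for all $t>0$. By \eqref{maximal}, the potential energy of $V_j$ and $|\omega_*\cdot\nabla V_j|^2$ both tend to $0$ in $L^1_{\mathrm{loc}}$. Taking $X=g\,\omega_*$ in \eqref{stress} shows that $\mu_*$ is invariant under translations along $\omega_*$.

The rescaled spheres $\{|y_j+s_jx|=r_j\}$ converge to the plane $\omega_*^\perp$. By the choice of $s_j$ and Lemma \ref{epsreg}, the energy densities of $V_j$ are locally bounded in the slab $\{|x\cdot\omega_*|<1/4\}$. Lemma \ref{limits} gives a limit $V$ in this slab, and $V$ is independent of $x\cdot\omega_*$. By translation invariance, $\mu_*=|\nabla V|^2dx$ on all of $\R^3$. It follows that
$$\mu_*(B_1)=\frac{\epsilon_0}2\qquad\text{and}\qquad\int_{\omega_*^\perp}|\nabla V|^2\le m .$$
Thus $V$ is bounded and nonconstant. Liouville's theorem excludes case (3) of Lemma \ref{limits}, and \eqref{gap} yields $m\ge8\pi$. Since $\lambda\le8\pi$, the measure $\nu$ is a single point mass. This contradicts \eqref{balance}.

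\medskip
\noindent\textbf{Step 3. Identification of the limit.} By Step 2 and Lemma \ref{epsreg}, $e_j$ is locally bounded on $\R^3\setminus\{0\}$. Lemma \ref{limits} and \eqref{small} give a $0$--homogeneous harmonic limit $v$ with $\nu=|\nabla v|^2d\omega$. As $\lambda>0$, \eqref{gap} implies $\lambda=8\pi$.

If $\gamma_jR_j^2\to\infty$, then $v=e^{i\alpha}n$ with $n$ conformal or anticonformal of degree $\pm1$. Such an $n$ is a conformal dilation along some axis, followed by an orthogonal map. If the dilation is not the identity, $|\nabla n|^2$ is a strictly monotone function of the height along this axis, and \eqref{balance} fails. Hence $v\in\Hh$.
\end{proof}

The hypothesis on $\Theta_j$ can always be arranged at an intermediate scale. Suppose that $A_j/A_j'\to0$ and $\epsilon_0\le\Theta_j(x_j,\cdot)\le8\pi+o(1)$ on $[A_j,A_j']$. Divide $[\log A_j,\log A_j']$ into $N_j$ equal intervals, where both $N_j$ and the length of the intervals tend to $\infty$. Let $\log R_j$ be the midpoint of an interval on which $\Theta_j$ increases least. Along a subsequence,
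\begin{equation}\label{pigeon}
\frac{R_j}{A_j}\to\infty,\qquad\frac{A_j'}{R_j}\to\infty,\qquad\Theta_j(x_j,tR_j)\to\lambda\in[\epsilon_0,8\pi]\quad\text{for every }t>0 .
\end{equation}

\begin{lem}\label{onecore}
Let $\psi_j$ be solutions on $B_{D_j}(y_j)$ with $\limsup\Theta_j(y_j,D_j)\le8\pi$. Suppose that $y_j,y_j'\in Z(\psi_j)$ and that $d_j:=|y_j-y_j'|$ satisfies $d_j/D_j\to0$. Then $\gamma_jd_j^2$ is bounded.
\end{lem}

\begin{proof}[\bf Proof]
Suppose that $\gamma_jd_j^2\to\infty$. By \eqref{lower}, we can apply \eqref{pigeon} at $y_j$ with $A_j=C\gamma_j^{-1/2}$ and $A_j'=d_j$. Proposition \ref{blowdown} gives $\Theta_j(y_j,R_j)\to8\pi$. By monotonicity, $\Theta_j(y_j,td_j)\to8\pi$ for every $t>0$. We now apply the proposition at the scale $d_j$. It shows that $|\psi_j\cdot\psi_j|\to1$ uniformly on $\p B_{d_j}(y_j)$. This is impossible, since this sphere contains $y_j'$.
\end{proof}

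\section{Empty cores and half--quantum loops}

\subsection{The degree of the director}

\begin{lem}\label{degree}
Let $\psi$ be smooth on $\overline{B_R}$, with $\|\psi-h\|_{L^\infty(\p B_R)}\le1/10$ for some $h\in\Hh$. Let $U$ be a smooth open set, possibly empty, such that $\overline U\subset B_R$, $Z(\psi)\subset U$, and $F\neq0$ on $\overline U$. Then $\psi\cdot\psi$ has no continuous square root on $\overline{B_R}\setminus U$. In particular, $Z(\psi)\neq\emptyset$.
\end{lem}

\begin{proof}[\bf Proof]
Suppose that $\psi\cdot\psi=\zeta^2$ with $\zeta$ continuous, and write $\psi/\zeta=p+iq$. Then $|p|^2-|q|^2=1$, so that $n:=p/|p|$ is continuous on $\overline{B_R}\setminus U$. If $h=e^{i\alpha}T\omega$, then $n$ is homotopic to $T\omega$ or to $-T\omega$ on $\p B_R$. Hence the degrees of $n$ on the components of $\p U$ add up to $\pm1$.

The vector $p$ is a real combination of $a$ and $b$, so $n\perp F$. Therefore $n\cos t+(F/|F|)\sin t$ is a homotopy from $n$ to $F/|F|$ on $\p U$. The latter map extends to $\overline U$, and has total degree $0$. This is a contradiction.

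If $Z(\psi)$ were empty, a square root would exist on the ball, and we could take $U=\emptyset$.
\end{proof}

\begin{proof}[\bf Proof of (1) and (3) in Theorem \ref{thmA}]
By \eqref{mono}, $\Theta(0,R)$ increases to a limit in $(0,8\pi]$. Proposition \ref{blowdown} applies to $\psi_j=\psi$ and any $R_j\to\infty$. This proves the two limits in item (1), and shows that $Z(\psi)$ is compact. It is nonempty by Lemma \ref{degree}. If the bound on the diameter failed, there would be monopoles $\psi_j$ and points $y_j,y_j'\in Z(\psi_j)$ with $\gamma_jd_j^2\to\infty$. This contradicts Lemma \ref{onecore} with $D_j=jd_j$.

Suppose now that $\psi$ has no zero. By \eqref{lagrange}, $F\neq0$ on $Z(\psi)$. We apply Lemma \ref{degree} on a large ball, with $U$ a small smooth neighborhood of $Z(\psi)$. Since there is no square root, $\psi\cdot\psi$ has odd winding number along some loop. Thus $\psi$ is an Alice ring.

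The winding number modulo $2$ is a homomorphism on $H_1(\R^3\setminus Z(\psi);\Z_2)$. Hence a half--quantum loop is nonzero in this group. Solutions of \eqref{EL} are real analytic, so the compact set $Z(\psi)$ can be triangulated \cite{Lo64}. By Alexander duality, the loop has odd linking number with a cycle modulo $2$ in the $1$--skeleton. Such a cycle is a sum of simple closed curves, and one of them has odd linking number with the loop. On this curve $\psi\neq0$ and $\psi\cdot\psi=0$.
\end{proof}

\subsection{Rigidity of the empty core}

In Appendix A.2 we show that
\begin{equation}\label{fbounds}
\frac2{r^2+2}\le1-f^2\le\frac5{r^2+5}.
\end{equation}

\begin{proof}[\bf Proof of (2) in Theorem \ref{thmA}]
We may assume that $x_0=0$. Put $v:=\psi/f$. The spin energy is homogeneous of degree four, so \eqref{EL} and \eqref{ode} give
$$\Delta v+\frac{2f'}f\,\p_rv+\frac2{r^2}\,v=\frac12f^2\,\nabla W(v)\qquad\text{in }\R^3\setminus\{0\}.$$
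Take the inner product with $\p_rv$ and integrate over $\p B_r$. The result is
\begin{equation}\label{Jprime}
J'(r)=\int_{\p B_r}\Big(\frac1r+\frac{2f'}f\Big)|\p_rv|^2+\Big(ff'+\frac{f^2}r\Big)W(v)\ \ge\ 0,
\end{equation}
where, with $\nabla_{\mathrm{tan}}$ denoting the gradient along the sphere,
$$J(r):=\int_{\p B_r}\frac12|\nabla_{\mathrm{tan}}v|^2-\frac12|\p_rv|^2+\frac12f^2W(v)+\frac{1-|v|^2}{r^2}.$$

Since $\psi(0)=0$ and $f'(0)>0$, the map $(r,\omega)\mapsto v(r\omega)$ is smooth on $[0,\infty)\times\Sp^2$. At $r=0$ it equals $M\omega$, where $M:=\nabla\psi(0)/f'(0)$. Linear functions are eigenfunctions on $\Sp^2$ with eigenvalue $2$. Hence
$$J(0^+)=4\pi+\int_{\Sp^2}\frac12|\nabla_{\mathrm{tan}}(M\omega)|^2-|M\omega|^2=4\pi .$$
Both $1-|\psi|^2$ and $1-f^2$ are nonnegative, so $(f^2-|\psi|^2)^2\le(1-|\psi|^2)^2+(1-f^2)^2$. Therefore
$$J(R)\le\frac1{2f(R)^2}\int_{\p B_R}\Big(e(\psi)+\frac12(1-f^2)^2\Big)+\int_{\Sp^2}\big(1-|\psi(R\omega)|^2\big)\,d\omega .$$
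Item (1) of the theorem shows that the last integral tends to $0$, and that $\liminf_{R\to\infty}\int_{\p B_R}e(\psi)\le8\pi$. With \eqref{fbounds}, we get $\liminf_{R\to\infty}J(R)\le4\pi$.

Thus $J$ is constant, and \eqref{Jprime} gives $\p_rv=0$. This means that $\psi=f(r)M\omega$. By item (1), $M\omega\in\Hh$.
\end{proof}

\part*{Part II: Existence of Alice rings}
\addcontentsline{toc}{part}{Part II: Existence of Alice rings}

\section{Instability of the hedgehog}

For real vector fields $\xi,\chi\in C_c^\infty(\R^3;\R^3)$, the coefficient of $t^2$ in the energy of $u+t(\xi+i\chi)$ is $Q(\xi)+Q(i\chi)$, where
$$Q(\xi)=Q_0(\xi)+2\int(u\cdot\xi)^2,\qquad Q(i\chi)=Q_0(\chi)+2\gamma\int|u\times\chi|^2,\qquad Q_0(\chi):=\int|\nabla\chi|^2-(1-f^2)|\chi|^2 .$$

\begin{proof}[\bf Proof of Theorem \ref{thmB}]
\textbf{Step 1. Upper bound.} By \cite{MP10}, $u$ is minimizing among real maps. Hence $Q(\xi)\ge0$ for all real $\xi$. Taking $\xi=e_k\times\chi$ and summing over $k$, we obtain
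$$0\le\sum_{k=1}^3Q(e_k\times\chi)=2Q_0(\chi)+2\int|u\times\chi|^2 .$$
Thus $u$ is stable for $\gamma=1/2$. The set of $\gamma>0$ for which $u$ is stable is closed, and $Q$ is nondecreasing in $\gamma$. It remains to bound its infimum $\gamma_c$ from below and to find a symmetric direction.

\medskip
\noindent\textbf{Step 2. Lower bound.} Take $\chi=\eta(r)e_3$ with $\eta:=(r^2+18)^{-2}$. This field is a limit in $H^1(\R^3)$ of compactly supported ones. The spherical mean of $|u\times\chi|^2$ is $\frac23f^2\eta^2$. Put $V_0:=2/(r^2+2)$. By \eqref{fbounds},
$$Q(i\chi)\le\int|\nabla\eta|^2-V_0\,\eta^2+\frac{4\gamma}3(1-V_0)\,\eta^2 .$$
The integrals in Appendix A.3 give $\int|\nabla\eta|^2=\frac16\int\eta^2$ and $\int V_0\,\eta^2=\frac{29}{128}\int\eta^2$. Hence
$$Q(i\chi)\le\Big(\frac{33}{32}\,\gamma-\frac{23}{384}\Big)\int\eta^2 .$$
It follows that $\gamma_c\ge23/396>1/18$.

\medskip
\noindent\textbf{Step 3. A symmetric direction.} Let $\gamma<\gamma_c$ and $Q(i\chi)<0$. The group $\mathrm O(3)$ acts on vector fields by $\chi\mapsto T\chi(T^{-1}\cdot)$, and this action preserves $Q(i\,\cdot)$. Write $\chi=\chi'+\chi''$, where $\chi'$ is the isotypic component of the standard three--dimensional representation. Then $Q(i\chi)=Q(i\chi')+Q(i\chi'')$.

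The mean over a sphere centered at $0$ is an equivariant map into the standard representation, so it vanishes on $\chi''$. Poincar\'e's inequality on spheres and \eqref{ode} give
$$Q(i\chi'')\ge\int|\p_r\chi''|^2+\Big(\frac2{r^2}-1+f^2\Big)|\chi''|^2=\int f^2\,\big|\p_r(\chi''/f)\big|^2\ge0 .$$
Therefore $Q(i\chi')<0$. We have $\chi'=\chi_1+\chi_2+\chi_3$, with $\chi_k=\alpha_k(r)\,x_k\,x+\beta_k(r)\,e_k$. The field $\chi_k$ is odd under the $k$--th coordinate reflection and even under the other two. Hence the three fields are orthogonal for $Q(i\,\cdot)$, and $Q(i\chi_k)<0$ for some $k$. After a rotation, $k=3$. The perturbation $i\chi_3$ is symmetric.
\end{proof}

\section{Construction of the rings}

\subsection{Limits of minimizers on large balls}

\begin{prop}\label{exist}
For every $\gamma>0$ there is a minimizing monopole. There is also a symmetric monopole which is minimizing among symmetric maps and satisfies $w_1,\dots,w_4\ge0$ in $\{z>0\}$.
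\end{prop}

\begin{proof}[\bf Proof]
\textbf{Step 1. Minimizers on balls.} Let $\psi_R$ minimize $E(\cdot\,;B_R)$ with boundary value $x/|x|$, either among all maps or among symmetric maps. Comparison with $x/|x|$ gives
\begin{equation}\label{upper}
E(\psi_R;B_R)\le8\pi R .
\end{equation}
The projection of $\C^3$ onto its closed unit ball does not increase $e$ and preserves the symmetry. So we may assume that $|\psi_R|\le1$.

In the symmetric case, replace each $w_k$ by $|w_k|$ in $\{z>0\}$ and extend by the prescribed parities. The boundary value is unchanged. The energy \eqref{symenergy} does not increase, because
$$\big||w_1||w_4|-|w_2||w_3|\big|\le|w_1w_4-w_2w_3| .$$
So we may also assume that $w_k\ge0$ in $\{z>0\}$. In both cases, $\psi_R$ is a smooth solution of \eqref{EL}.

\medskip
\noindent\textbf{Step 2. A defect near the center.} By \eqref{upper}, the maps $\psi_R(R\,\cdot)$ have a weak limit $v\in H^1(B_1;\N)$ along a sequence $R\to\infty$. Its boundary value is $x$. The map $v\cdot v\in H^1(B_1;\Sp^1)$ equals $e^{2i\theta}$ for some $\theta\in H^1(B_1)$ \cite{BZ88}. The trace of $\theta$ takes values in $\pi\Z$, hence is constant, and we normalize it to be $0$. Then $n:=e^{-i\theta}v$ maps into $\Sp^2$ with boundary value $x$, and
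$$\int_{B_1}|\nabla\theta|^2+|\nabla n|^2=\int_{B_1}|\nabla v|^2\le8\pi .$$
By Brezis--Coron--Lieb \cite{BCL86}, $x/|x|$ is the unique minimizer of the Dirichlet integral among maps in $H^1(B_1;\Sp^2)$ with this boundary value. Its energy is $8\pi$. Hence $v=x/|x|$, and the rescaled energy densities converge to $2|x|^{-2}$ in $L^1(B_1)$.

By Lemma \ref{epsreg}, the convergence to $v$ is locally uniform on $B_1\setminus\{0\}$. Lemma \ref{degree} now provides points $y_R\in Z(\psi_R)$ with $|y_R|=o(R)$. By \eqref{mono} and \eqref{upper},
\begin{equation}\label{thetaR}
\Theta(y_R,r)\le\frac{8\pi R}{R-|y_R|}=8\pi+o(1)\qquad\text{for }r\le R-|y_R| .
\end{equation}

\medskip
\noindent\textbf{Step 3. The limit.} Since $|\psi_R|\le1$, elliptic estimates give a limit $\psi$ of $\psi_R(y_R+\cdot)$ in $C^\infty_{\mathrm{loc}}(\R^3)$. It solves \eqref{EL}, and $\Theta(0,r)\le8\pi$ for all $r$ by \eqref{thetaR}. It is not constant, for otherwise $W(\psi(0))>0$ would give cubic energy growth. Thus $\psi$ is a monopole. Minimality under compactly supported perturbations passes to the limit. This proves the first assertion.

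In the symmetric case, $-y_R\in Z(\psi_R)$ as well. By \eqref{thetaR} and Lemma \ref{onecore}, $y_R$ stays bounded. We may therefore pass to the limit without translating. This preserves the symmetry, the signs, and minimality among symmetric maps.
\end{proof}

\begin{proof}[\bf Proof of (1) in Theorem \ref{thmC}]
Existence is given by Proposition \ref{exist}. For $\gamma<\gamma_c$, Theorem \ref{thmB} shows that no map $e^{i\alpha}Tu(\cdot-x_0)$ is stable. By Theorem \ref{thmA}, every stable monopole is then an Alice ring.
\end{proof}

\subsection{Location of the symmetric vortices}

\begin{proof}[\bf Proof of (2) in Theorem \ref{thmC}]
Let $\psi$ be the symmetric monopole of Proposition \ref{exist}. Each of its blow--down limits $M\omega\in\Hh$ is symmetric and has nonnegative components in $\{z>0\}$. The axial symmetry gives $M=\operatorname{diag}(\lambda_1,\lambda_1,\lambda_3)$ with $|\lambda_1|=|\lambda_3|=1$. The parities make these numbers real, and the signs make them equal to $1$. Hence $\psi(x)-x/|x|\to0$ as $|x|\to\infty$.

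Suppose that $\psi$ has a zero. By Theorem \ref{thmA}, $\psi$ is a hedgehog. Its only zero is the origin by symmetry, and so $\psi=u$ by the behavior at infinity. This contradicts Theorem \ref{thmB} and the minimality of $\psi$ among symmetric maps. Thus $\psi$ is an Alice ring. Since $\psi(0)=iw_4(0)e_3$, we have $w_4(0)>0$.

The functions $w_3$ and $w_4$ are smooth on $\R^3$ and satisfy
\begin{align*}
-\Delta w_3+2\gamma w_2^2\,w_3&=(1-|w|^2)\,w_3+2\gamma\,w_1w_2w_4,\\
-\Delta w_4+2\gamma w_1^2\,w_4&=(1-|w|^2)\,w_4+2\gamma\,w_1w_2w_3 .
\end{align*}
The right--hand sides are nonnegative in $\{z>0\}$, and neither function vanishes identically there. By the strong maximum principle, both are positive in $\{z>0\}$. It follows from \eqref{imag} and the parities that
\begin{equation}\label{sign}
\operatorname{Im}(\psi\cdot\psi)>0\ \text{ in }\{z>0\},\qquad\operatorname{Im}(\psi\cdot\psi)<0\ \text{ in }\{z<0\}.
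\end{equation}

On the plane $\{z=0\}$, $\psi\cdot\psi=w_1^2-w_4^2$ is a real analytic function of $\rho$. It is negative at $0$ and tends to $1$ at infinity. So it has finitely many zeros, and it changes sign at an odd number of them. By \eqref{sign}, the corresponding circles form the whole defect set. Again by \eqref{sign}, the winding number along a small meridian is $\pm1$ at a change of sign, and $0$ at any other zero.
\end{proof}

\section{Size of the rings}

\begin{proof}[\bf Proof of (3) in Theorem \ref{thmC}]
We take $\Gamma=1$.

\medskip
\noindent\textbf{Step 1. Stable monopoles satisfy $e(\psi)\le C\gamma$.} Suppose that there are stable monopoles $\psi_j$ and points $x_j$ such that $m_j:=e(\psi_j)(x_j)$ satisfies $m_j/\gamma_j\to\infty$. Interior gradient estimates show that $m_j$ is bounded. By Lemma \ref{epsreg}, $\Theta_j(x_j,9m_j^{-1/2})>\epsilon_0$. We apply \eqref{pigeon} with $A_j=9m_j^{-1/2}$ and $A_j'=\gamma_j^{-1/2}$. The resulting scales satisfy $R_j\to\infty$ and $\gamma_jR_j^2\to0$. Let $v$ be the limit of $v_j$ given by Proposition \ref{blowdown}.

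Fix a radial function $\eta\in C_c^\infty(\R^3\setminus\{0\})$. On its support, $\widehat v_j:=v_j/|v_j|$ is defined for large $j$, and converges to $v$ in $H^1$. Put $\Lambda_j:=R_j^2(1-|v_j|^2)$. Testing the rescaled equation with $\eta^2v_j/|v_j|^2$ gives
\begin{equation}\label{multiplier}
\int\Lambda_j\,\eta^2\longrightarrow\int|\nabla v|^2\eta^2 .
\end{equation}
If a perturbation $\xi$ satisfies $\langle\xi,v_j\rangle=0$ pointwise, stability implies
$$\int|\nabla\xi|^2-\Lambda_j|\xi|^2+C\gamma_jR_j^2\,|\xi|^2\ge0 .$$
Following Schoen--Uhlenbeck \cite{SU84}, we take $\xi=\eta\,(N-\langle N,\widehat v_j\rangle\widehat v_j)$ and sum over an orthonormal basis of vectors $N$ in $\R^6$. This gives
$$\int5|\nabla\eta|^2+2|\nabla\widehat v_j|^2\eta^2-5\Lambda_j\,\eta^2\ge-o(1).$$
We pass to the limit using \eqref{multiplier} and $\int_{\Sp^2}|\nabla v|^2=8\pi$, and obtain
$$5\int|\nabla\eta|^2\ge3\int|\nabla v|^2\eta^2=6\int\frac{\eta^2}{|x|^2}.$$
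This fails for some $\eta$, since the best constant in Hardy's inequality for radial functions on $\R^3$ is $1/4$.

\medskip
\noindent\textbf{Step 2. The density.} By Step 1, $(1-|\psi|^2)^2\le2C\gamma$. Hence $|\psi|^2\ge1/2$ when $\gamma$ is small. The bounded nonnegative function $\phi:=1-|\psi|^2$ then satisfies
$$-\Delta\phi+\phi\le-\Delta\phi+2|\psi|^2\phi=2|\nabla\psi|^2+8\gamma|F|^2\le4\,e(\psi)\le4C\gamma\qquad\text{on }\R^3 .$$
The maximum principle gives $\phi\le4C\gamma$.

\medskip
\noindent\textbf{Step 3. The diameter.} The upper bound is contained in Theorem \ref{thmA}. For the lower bound, take $y\in Z(\psi)$. By \eqref{lagrange} and Step 2, $|F(y)|\ge1/4$. By Step 1, $|\nabla F|\le C\gamma^{1/2}$. Hence $F\neq0$ on the closure of $U:=B_{c\gamma^{-1/2}}(y)$, for a universal $c>0$.

Suppose that $Z(\psi)\subset U$. For large $R$, the set $\overline{B_R}\setminus U$ is simply connected, so $\psi\cdot\psi$ has a continuous square root on it. This contradicts Lemma \ref{degree}. Therefore $\operatorname{diam}Z(\psi)\ge c\gamma^{-1/2}$.
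\end{proof}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

\subsection*{A.1\quad Proof of Lemma \ref{epsreg}}

The argument follows Chen--Struwe \cite{CS89}. The point is that the constants do not depend on a lower bound for $\gamma$. We first show that
\begin{equation}\label{key}
1-|\psi|^2+\gamma|F|\le C\big(|\nabla W(\psi)|+W(\psi)\big)\qquad\text{for }|\psi|\le1 .
\end{equation}
If $|\psi|^2\le1/2$, this follows from $W\ge1/8$. Let $|\psi|^2\ge1/2$. The identity
$$\langle\psi,\nabla W\rangle=-2|\psi|^2\big(1-|\psi|^2\big)+8\gamma|F|^2$$
gives $1-|\psi|^2\le|\nabla W|+4W$. Next write $\psi=|\psi|e^{i\theta}(n\cos t+i\,n'\sin t)$, with $n,n'$ orthonormal in $\R^3$ and $t\in[0,\pi/4]$. Then $|F|=\frac12|\psi|^2\sin2t$, and differentiation in $t$ shows that
$$|\nabla W|\ge2\gamma|\psi|^4\sin2t\cos2t,\qquad W\ge\frac\gamma2|\psi|^4\sin^22t .$$
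Since $\sin2t+\cos2t\ge1$, we get $\gamma|F|\le\gamma|\psi|^4\sin2t\le\frac12|\nabla W|+2W$. This proves \eqref{key}.

Each term of $W$ is a multiple of the squared norm of a quadratic map. Hence $D^2W\ge-C(1-|\psi|^2+\gamma|F|)$ on the unit ball. From $2\Delta\psi=\nabla W$, we compute
$$\Delta e(\psi)=2|\nabla^2\psi|^2+\frac12|\nabla W|^2+2\sum_kD^2W(\p_k\psi,\p_k\psi).$$
Now \eqref{key} and Young's inequality give \eqref{bochner}.

Suppose that $\Theta(x,r)\le\epsilon_0$. Let $y$ maximize $(r/2-|y-x|)^2e(\psi)(y)$ on $\overline{B_{r/2}(x)}$. Put $d:=r/2-|y-x|$ and $m:=e(\psi)(y)$. Then $e(\psi)\le4m$ on $B_{d/2}(y)$. Assume that $md^2>4$, so that $s:=m^{-1/2}<d/2$. By \eqref{bochner}, $\Delta e(\psi)\ge-4C_0s^{-2}e(\psi)$ on $B_s(y)$. The mean value inequality and \eqref{mono} yield
$$m\le Cs^{-3}\int_{B_s(y)}e(\psi)=Cm\,\Theta(y,s)\le Cm\,\Theta(y,r/2)\le2C\epsilon_0\,m .$$
This is impossible if $\epsilon_0$ is small. Thus $md^2\le4$, and $e(\psi)\le64r^{-2}$ on $B_{r/4}(x)$. \qed

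\subsection*{A.2\quad Proof of \eqref{fbounds}}

Denote by $\mathscr Lf$ the left--hand side of the equation in \eqref{ode}. For $g:=r/\sqrt{r^2+c}$, we have
$$\mathscr Lg=\frac g{r^2+c}\Big(c-2-\frac{3c}{r^2+c}\Big),\qquad\big(r^2g^2(f/g)'\big)'=r^2f\big(g\,(f^2-g^2)-\mathscr Lg\big).$$
Let $c=2$, so that $\mathscr Lg\le0$. On a component of $\{f>g\}$, the function $r^2g^2(f/g)'$ is strictly increasing. It is nonnegative at the left end of this component. Hence $f/g$ increases and exceeds $1$, although its limit at the right end, finite or infinite, is $1$. Therefore $f\le g$. For $c=5$ we have $\mathscr Lg\ge0$, and the same argument with reversed signs gives $f\ge g$. \qed

\subsection*{A.3\quad Integrals used in Section 4}

For $c,d>0$, we have $\int_0^\infty\frac{r^2\,dr}{(r^2+c^2)(r^2+d^2)}=\frac\pi{2(c+d)}$. Differentiating three times with respect to $c^2$ gives
$$\int_0^\infty\frac{r^2\,dr}{(r^2+c^2)^4(r^2+d^2)}=\frac\pi{32c^5}\cdot\frac{5c^2+4cd+d^2}{(c+d)^4}.$$
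Moreover,
$$\int_0^\infty\frac{r^2\,dr}{(r^2+c^2)^4}=\frac\pi{32c^5},\qquad\int_0^\infty\frac{16\,r^4\,dr}{(r^2+c^2)^6}=\frac{3\pi}{32c^7}.$$
With $c=3\sqrt2$ and $d=\sqrt2$, these give the ratios $3/c^2=1/6$ and $2(5c^2+4cd+d^2)/(c+d)^4=29/128$.

\end{document}
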